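\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}

\numberwithin{equation}{section}

\title[Scrolls with non-Noetherian symbolic Rees algebras]
{Rational normal scrolls with non-Noetherian symbolic Rees algebras
and Quot schemes which are not Mori dream spaces}
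\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study the finite generation of three algebras attached to
unbalanced vector bundles on the projective line.
First, we show that the symbolic Rees algebra of a smooth rational normal scroll
need not be Noetherian.
Second, we give a Quot scheme of points on the projective line
which is not a Mori dream space.
Finally, we give a counterexample to Hilbert's fourteenth problem
in which $\mathbb G_a^2$ acts through a pencil of square-zero matrices.
The examples are explicit and are valid over every field.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study symbolic powers of the ideals of rational normal scrolls,
and we show that the finiteness theorems of \cite{Con} and \cite{Nam}
for balanced scrolls fail in general.
Let $k$ be a field and set $S_a=H^0(\PP^1,\cO(a))$.
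For positive integers $a_1,\ldots,a_s$, the {\it rational normal scroll}
\[
X=X(a_1,\ldots,a_s)\subset \PP(W),\qquad W=S_{a_1}^*\oplus\cdots\oplus S_{a_s}^*,
\]
consists of the points $(c_1\mathrm{ev}_t,\ldots,c_s\mathrm{ev}_t)$,
where $\mathrm{ev}_t$ is the evaluation at $t\in\PP^1$ and the $c_i$ are scalars.
Here $\PP(W)$ is the space of lines in $W$.
The scroll is a smooth toric variety of minimal degree, and its ideal $I\subset k[W]$
is generated by the $2\times 2$ minors of a matrix with two rows and $s$ Hankel blocks.
The symbolic power $I^{(m)}$ consists of the polynomials
which vanish to order at least $m$ along $X$, and
\[
\mathcal R_s(I)=\bigoplus_{m\ge 0}I^{(m)}
\]
is the {\it symbolic Rees algebra}.
It is Noetherian if and only if it is finitely generated over $k$.
This is also equivalent to the finite generation of the Cox ring of the blow-up of $\PP(W)$ along $X$,
that is, to this blow-up being a Mori dream space \cite{HK}.

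Cowsik \cite{Cow} asked whether the symbolic Rees algebra of a prime ideal
in a regular ring is Noetherian.
The first counterexample is due to Roberts \cite{Rob}.
Counterexamples among space monomial curves in characteristic zero were found in \cite{GNW},
and counterexamples over every field in \cite{ST}.
On the other hand, the answer is positive for the classical determinantal ideals;
see \cite{DEP}, \cite{Sul} and the survey \cite{GrS}.
Rational normal scrolls are among the simplest determinantal varieties,
and the equations of their ordinary Rees algebras are known for all $a_1,\ldots,a_s$
by work of Sammartano \cite{Sam}.
To our knowledge, Cowsik's question has been open for arbitrary scrolls.

\subsection{When the bundle is balanced}

We recall what is known about this question and about two related ones.
The bundle $\bigoplus\cO(a_i)$, or the scroll, is called {\it balanced} if $|a_i-a_j|\le 1$ for all $i,j$.
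Let $I_j$ be the ideal of the secant variety swept out by the spans of $j-1$ points of $X$.
For a balanced scroll we have
\begin{equation}\label{eq:perfect}
I^{(m)}=\sum I_2^{\,e_2}I_3^{\,e_3}I_4^{\,e_4}\cdots
\qquad (e_2+2e_3+3e_4+\cdots\ge m).
\end{equation}
This is due to De Concini--Eisenbud--Procesi \cite{DEP} when all $a_i$ equal $1$,
to Conca \cite{Con} when $s=1$, and to Nam \cite{Nam} in general.
Since $I_j=0$ for large $j$, the formula implies that $\mathcal R_s(I)$ is Noetherian.
Ideals with this property are called $1$-differentially perfect in \cite{Sul}.

The second question concerns the scheme $\Quot_d(\mathcal N)$ of quotients of length $d$
of a vector bundle $\mathcal N$ of rank at least two on $\PP^1$.
It is a smooth projective variety.
Over $\mathbb C$, its Picard number is two and its nef cone is known for every $\mathcal N$ \cite{GS}.
For trivial $\mathcal N$ it is a Mori dream space, see \cite{Ito}.
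Recently Gangopadhyay and Ito \cite{GI} proved that, for any bundle on a complex curve of genus at least two,
the Quot schemes with fixed determinant are Mori dream spaces
when the degree is sufficiently large with respect to the bundle.

The third question is Hilbert's fourteenth problem for actions of the form
\begin{equation}\label{eq:squarezero}
(t_1,\ldots,t_g)\cdot(u,w)=(u,\ w+t_1M_1u+\cdots+t_gM_gu),\qquad (t_1,\ldots,t_g)\in\mathbb G_a^g,
\end{equation}
where the $M_i$ are linear maps. We call them {\it square-zero actions}.
The actions of Nagata \cite{Nag} are those with diagonal $M_i$.
Mukai \cite{Mu1} found a counterexample of this kind with $g=3$,
and Totaro \cite{Tot} found counterexamples of Nagata's type over every field.
For $g=2$ and general diagonal matrices, the invariants are finitely generated
by Mukai \cite{Mu2} and Castravet--Tevelev \cite{CT}.
Very recently Tevelev \cite{Tev} gave a linear action of $\mathbb G_a^2$ on $\mathbb C^7$
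whose invariants are not finitely generated.
That action involves a Jordan block of size five, so it is not of the form \eqref{eq:squarezero}.

\subsection{Results}

We show that finite generation fails in all three questions.
The field $k$ is arbitrary.
First, we answer Cowsik's question for scrolls.

\begin{thmA}[Section \ref{sec:A}]\label{thm:A}
Assume that the values $57$, $59$ and $64$ occur among $a_1,\ldots,a_s$
at least $58$, $60$ and $65$ times, respectively.
Then the symbolic Rees algebra of the scroll $X(a_1,\ldots,a_s)$ is not Noetherian.
Equivalently, the blow-up of the projective space along this scroll is not a Mori dream space.
\end{thmA}

The smallest of these scrolls has dimension $183$ and lies in $\PP^{11188}$.
In particular, the formula \eqref{eq:perfect} does not extend to all scrolls.

Second, we consider Quot schemes.

\begin{thmA}[Section \ref{sec:B}]\label{thm:B}
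Let $\mathcal N=(\cO(2)\oplus\cO\oplus\cO(-5))^{\oplus 58}$ on $\PP^1$.
The Cox ring of $\Quot_{58}(\mathcal N)$ is not finitely generated.
Hence $\Quot_{58}(\mathcal N)$ is not a Mori dream space.
\end{thmA}

Third, we show that the theorem of Mukai and Castravet--Tevelev
does not extend from diagonal pencils of matrices to arbitrary pencils.
Let $\ell\in S_1\cong\mathbb G_a^2$ act on $S_a\oplus S_{a+1}$ by $(u,w)\mapsto(u,w+\ell u)$.
Over a finite field, invariants are understood for the algebraic group.

\begin{thmA}[Section \ref{sec:C}]\label{thm:C}
The ring of invariants of the square-zero action of $\mathbb G_a^2$ on
\[
V=(S_{31}\oplus S_{32})^{\oplus 65}\oplus(S_{33}\oplus S_{34})^{\oplus 69}
\oplus(S_{38}\oplus S_{39})^{\oplus 79}
\]
is not finitely generated.
\end{thmA}

The three theorems have a common source.
Let $Y(r,e)$ be the variety of coherent sheaves $E$ of rank $r$ and degree $e$ on $\PP^1$
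with $H^1(E(-2))=0$, equipped with bases of $H^0(E(-2))$, $H^0(E)$ and $H^0(E(5))$.
We prove in Theorem \ref{thm:main} that the ring of regular functions on $Y(r,e)$
is not finitely generated when $e=58+r+7c$ with $c\ge 0$.
The theorems above correspond to the following cases.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$(r,e)$ & general sheaf $E$ & sizes of the three bases & result\\
\hline\hline
$(1,59)$ & $\cO(59)$ & $58,\ 60,\ 65$ & Theorem \ref{thm:A}\\
\hline
$(0,58)$ & torsion sheaf & $58,\ 58,\ 58$ & Theorem \ref{thm:B}\\
\hline
$(2,67)$ & $\cO(33)\oplus\cO(34)$ & $65,\ 69,\ 79$ & Theorem \ref{thm:C}\\
\hline
\end{tabular}
\end{center}
To prove Theorem \ref{thm:main}, we present $E$ by a pencil of matrices
and work near a singular pencil.
There the spaces $H^0(E(-2))$ and $H^0(E(5))$ are governed by
two different flattenings of one generic tensor of format $10\times 2\times 6$.
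From this tensor we recover the Cox ring of the projectivization of
a generic rank two Steiner bundle on $\PP^2$,
and a count of sections shows that this ring is not finitely generated.

\begin{remark}
We have not tried to minimize the numbers.
In particular, we do not determine the least value of $\max a_i-\min a_i$
for which finite generation can fail.
By \cite{Nam} and Theorem \ref{thm:A}, it lies between $2$ and $7$.
\end{remark}

\begin{remark}
Several ingredients are classical.
The special bundle of Section \ref{sec:special} is obtained by the construction used in \cite{Laz},
and it plays the role of Nagata's specialization of sixteen points to a quartic curve \cite{Nag}.
Semicontinuity from a special member was used in a similar way by Ottem \cite{Ott}
for hypersurfaces of Picard number two.
The passage between invariants of a group and of a subgroup
is the transfer principle, see \cite{Gro}.
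\end{remark}

The paper is arranged in the following way.
In Section \ref{sec:plane}, we construct the bundle on $\PP^2$ and
a ring of invariants $T$ which is not finitely generated.
In Section \ref{sec:based}, we define $Y(r,e)$ and show that the finite generation
of its ring of functions would imply that of $T$.
In Section \ref{sec:apps}, we deduce Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.

\section{A Steiner bundle on the projective plane}\label{sec:plane}

The algebras in Theorems \ref{thm:A} and \ref{thm:C} and the ring of functions on $Y(r,e)$
are compatible with field extensions, and finite generation is not affected by such an extension.
So, except in Section \ref{sec:B}, we assume that $k$ is algebraically closed and uncountable.
We write $k[Z]$ for the ring of regular functions on a variety $Z$.
We will use the following standard facts about a $k$-algebra $R$.
All group actions are rational.
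\begin{itemize}
\item[(F1)] If $R$ is finitely generated and $G$ is reductive,
then $R^G$ is finitely generated (Hilbert, Nagata, Haboush; see \cite{MFK}).
\item[(F2)] If an affine algebraic group $G$ acts on $R$ and there is an equivariant homomorphism $k[G]\to R$,
where $G$ acts on itself by left translations, then $R\cong k[G]\otimes R^G$.
\item[(F3)] If $R=\bigoplus_{j\ge0}R_j$ is finitely generated,
then so is $R_0$, and $R_1$ is a finite $R_0$-module.
\end{itemize}

\subsection{A special bundle}\label{sec:special}

Let $C\subset\PP^2$ be a smooth quartic curve and let $L$ be a line bundle on $C$
of degree zero and of infinite order.
The line bundle $L^{-1}(4)$ has degree $16$, so it is generated by two sections.
Let $F_0$ be the dual of the kernel of the resulting surjection $\cO_{\PP^2}^{\oplus2}\to L^{-1}(4)$.
It is a vector bundle of rank two.
Since $\mathcal{E}xt^1(L^{-1}(4),\cO_{\PP^2})=L$, we have an exact sequence
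\begin{equation}\label{eq:F0}
0\longrightarrow\cO^{\oplus 2}\longrightarrow F_0\longrightarrow L\longrightarrow 0.
\end{equation}
Thus $h^0(F_0)=h^1(F_0)=2$, $h^2(F_0)=0$ and $c_1(F_0)=4$.
By the Riemann--Roch theorem, $c_2(F_0)=16$.

\begin{lem}\label{lem:special}
The bundle $F_0$ has the following properties.
\begin{itemize}
\item[(i)] $h^0(\Sym^aF_0)\le a+1$ for all $a\ge0$.
\item[(ii)] $H^2((\Sym^aF_0)(j))=0$ for all $a\ge 0$ and $j\ge-2$.
\item[(iii)] $\Ext^2(F_0,F_0)=0$, and
$\Ext^1(F_0,F_0)\to\Hom(H^0(F_0),H^1(F_0))$ is surjective.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\mathcal L$ be the tautological line bundle on the smooth threefold $\operatorname{Proj}\Sym F_0$,
so that $H^0(\mathcal L^a)=H^0(\Sym^aF_0)$.
The two sections in \eqref{eq:F0} are sections of $\mathcal L$.
Their common zero scheme is $\operatorname{Proj}\Sym L\cong C$, and $\mathcal L$ restricts to $L$ on it.
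Let $\mathcal J$ be its ideal sheaf.
As the codimension is two, the two sections form a regular sequence, and
\[
\mathcal L^a\otimes\mathcal J^j/\mathcal J^{j+1}\cong (L^{a-j})^{\oplus(j+1)}.
\]
This sheaf has no nonzero section unless $j=a$, because $L$ has degree zero and infinite order.
A nonzero section of $\mathcal L^a$ vanishes to finite order along $C$.
Hence $h^0(\mathcal L^a)\le a+1$.

(ii) The injection $\Sym^a(\cO^{\oplus2})\to\Sym^aF_0$ has cokernel supported on $C$,
and $H^2(\cO(j))=0$.

(iii) The restriction $F_0|_C$ is an extension of $L$ by $L^{-1}(4)$.
These have degrees $0$ and $16$, while $\deg L(-3)=-12$. So $\Hom(F_0,L(-3))=0$,
and $\Ext^2(L,F_0)=0$ by Serre duality.
Applying $\Hom(-,F_0)$ to \eqref{eq:F0}, we see that
$\Ext^1(F_0,F_0)$ surjects onto $\Ext^1(\cO^{\oplus2},F_0)=\Hom(H^0(F_0),H^1(F_0))$,
and that $\Ext^2(F_0,F_0)$ injects into $H^2(F_0)^{\oplus2}=0$.
\end{proof}

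Next we deform $F_0$ to a bundle with a linear resolution.

\begin{prop}\label{prop:steiner}
There is a vector bundle $F$ on $\PP^2$ with a resolution
\begin{equation}\label{eq:steiner}
0\longrightarrow\cO(-1)^{\oplus 6}\longrightarrow\cO^{\oplus 8}\longrightarrow F(1)\longrightarrow0
\end{equation}
such that
\begin{equation}\label{eq:bounds}
h^0(\Sym^aF)\le a+1\quad\text{and}\quad H^2((\Sym^aF)(1))=0\qquad\text{for all } a\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Write $F_0$ as a quotient of a sum of copies of $\cO(-m)$ with kernel $\mathcal G$,
where $m$ is so large that $H^1(F_0(m))=H^2(F_0(m))=0$.
Then $\Ext^1(\mathcal G,F_0)\cong\Ext^2(F_0,F_0)=0$,
so the Quot scheme is smooth at this quotient \cite[Section 2.2]{HL}.
Its tangent space $\Hom(\mathcal G,F_0)$ surjects onto $\Ext^1(F_0,F_0)$.
By Lemma \ref{lem:special} (iii), there is therefore a family of vector bundles $F_t$
over a smooth connected pointed curve, with special member $F_0$,
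whose Kodaira--Spencer class induces an isomorphism $H^0(F_0)\to H^1(F_0)$.

Near $t=0$, the cohomology of $F_t$ is computed by a $2\times 2$ matrix of functions.
This matrix vanishes at $t=0$ and its derivative there is, up to sign, the isomorphism just chosen.
Its determinant is thus not identically zero, and all cohomology of $F_t$ vanishes for general $t$.
Let $F=F_t$ for a very general $t$.
By semicontinuity and Lemma \ref{lem:special}, we have \eqref{eq:bounds} and $H^2(F(-1))=0$.

Since $H^1(F)=H^2(F(-1))=0$, the bundle $F(1)$ is $0$-regular in the sense of Castelnuovo--Mumford.
So it is globally generated and $h^0(F(1))=\chi(F(1))=8$.
Let $\mathcal K$ be the kernel of the evaluation map $\cO^{\oplus8}\to F(1)$.
We have $H^1(\mathcal K)=0$ and $H^2(\mathcal K(-1))=H^1(F)=0$.
Hence $\mathcal K(1)$ is $0$-regular, and so it is globally generated.
It has rank $6$ and $c_1=0$, so it is trivial.
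\end{proof}

Any bundle $F$ as in \eqref{eq:steiner} has $c_1=4$ and $c_2=16$.
Its Chern roots are $2H\pm x$, where $H$ is the class of a line and $x^2=-12H^2$.
The Chern roots of $(\Sym^aF)(1)$ are $(2a+1)H+(a-2i)x$ for $0\le i\le a$.
Since $\sum_i(a-2i)^2=a(a+1)(a+2)/3$, the Riemann--Roch theorem gives
\begin{equation}\label{eq:RR}
\chi((\Sym^aF)(1))=(a+1)^2(2a+3)-2a(a+1)(a+2)=(a+1)(a+3).
\end{equation}

\subsection{A ring of invariants of a tensor}

Let $P$, $Q$ and $N$ be vector spaces of dimensions $10$, $2$ and $6$.

\begin{definition}\label{def:T}
We denote by $T$ the ring of polynomials $f(\gamma,y,w)$ in
\[
\gamma\in\Hom(P,Q\otimes N),\qquad y\in\Hom(P,N),\qquad w\in Q\otimes N
\]
such that $f(\gamma,\ y+(u\otimes 1)\gamma,\ w+\gamma(p))=f(\gamma,y,w)$
for all $u\in Q^*$ and $p\in P$.
\end{definition}

\begin{prop}\label{prop:T}
The ring $T$ is not finitely generated.
\end{prop}

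\begin{proof}
Assume that $T$ is finitely generated.

First we enlarge the symmetry group.
Set $\Sigma=Q\oplus k$ and $\sigma_0=(0,1)\in\Sigma$.
We regard $\Gamma=(\gamma,y)$ as a point of $\mathcal H=\Hom(P,\Sigma\otimes N)$.
Let $\mathcal C$ be the ring of polynomials in $(\Gamma,\sigma,v)\in\mathcal H\times\Sigma\times(\Sigma\otimes N)$
which are invariant under
\[
v\longmapsto v+\Gamma(p)+\sigma\otimes\nu\qquad(p\in P,\ \nu\in N).
\]
The group $\SL(\Sigma)$ acts on $\mathcal C$.
We have $\Sigma\setminus\{0\}=\SL(\Sigma)/(\SL(Q)\ltimes Q^*)$ with base point $\sigma_0$,
and the origin has codimension three in $\Sigma$.
So setting $\sigma=\sigma_0$ identifies the $\SL(\Sigma)$-invariant polynomials in $(\Gamma,\sigma,v)$
with the $(\SL(Q)\ltimes Q^*)$-invariant polynomials in $(\Gamma,v)$.
Invariance under $\sigma_0\otimes N$ means that a polynomial depends on $v$
only through its image $w\in Q\otimes N$.
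An element $u\in Q^*$ fixes $\gamma$ and $w$ and sends $y$ to $y+(u\otimes1)\gamma$.
Therefore
\[
\mathcal C^{\SL(\Sigma)}\cong T^{\SL(Q)},
\]
and this ring is finitely generated by (F1).

Second we pass to the generic point of $\mathcal H$.
View $\Gamma$ as a $3\times 60$ matrix and let $D$ be the determinant of three of its columns.
Where $D\neq0$, these columns, with the first one divided by $D$,
define an equivariant map to $\SL(\Sigma)$.
Since $k[\mathcal H]\subset\mathcal C$, it follows from (F2) that $\mathcal C[1/D]$ is finitely generated.
So $\mathcal C_K=\mathcal C\otimes_{k[\mathcal H]}K$ is finitely generated over the function field $K$ of $\mathcal H$.

Third we describe $\mathcal C_K$. On $\PP(\Sigma)=\PP^2$, set
\[
\mathcal S_\Gamma=\operatorname{coker}\bigl((P\otimes\cO)\oplus(\cO(-1)\otimes N)
\longrightarrow\Sigma\otimes N\otimes\cO\bigr).
\]
The bundle $F(1)$ of Proposition \ref{prop:steiner} has this form.
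Indeed, the first map of \eqref{eq:steiner} is a linear map $\Sigma\otimes N\to k^8$.
It is surjective, since otherwise $F(1)$ would be $\cO\oplus\cO(6)$, whereas $H^0(F)=0$.
We take for $\Gamma$ an isomorphism of $P$ onto its kernel.
By semicontinuity, the generic member $\mathcal S$ over $K$ is a vector bundle of rank two,
and $\mathcal F=\mathcal S(-1)$ satisfies \eqref{eq:bounds}.

The invariance conditions are $k[\mathcal H]$-linear, so they commute with the localization to $K$.
Hence the elements of $\mathcal C_K$ of degree $a$ in $v$ and degree $b$ in $\sigma$
are the sections of $(\Sym^a\mathcal S^\vee)(b)$.
As $\mathcal S^\vee\cong\mathcal S(-6)=\mathcal F(-5)$, we obtain the bigrading
\[
\mathcal C_K=\bigoplus_{a\ge0,\ j\in\mathbb Z}R_{a,j},\qquad
R_{a,j}=H^0(\PP^2_K,(\Sym^a\mathcal F)(j)),\qquad j=b-5a .
\]
By \eqref{eq:bounds} and \eqref{eq:RR},
\begin{equation}\label{eq:growth}
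\dim_K R_{a,0}\le a+1\quad\text{and}\quad\dim_K R_{a,1}\ge(a+1)(a+3).
\end{equation}

Suppose that $s\in R_{a,j}$ is nonzero and $j<0$.
Multiplying $s^m$ by the forms of degree $-mj$ in $\sigma$, we get $\dim R_{ma,0}\ge\binom{m+2}{2}$.
This is impossible for large $m$.
So the grading by $j$ is nonnegative.
By (F3), $\bigoplus_aR_{a,1}$ is a finite module over $\bigoplus_aR_{a,0}$.
The first inequality in \eqref{eq:growth} then shows that $\dim R_{a,1}$ grows at most linearly in $a$.
This contradicts the second inequality.
\end{proof}

\section{Based sheaves on the projective line}\label{sec:based}

We now realize the ring $T$ in terms of sheaves on $\PP^1$.
Fix integers $e>r\ge0$, and set
\[
J=\{-2,0,5\},\qquad n_b=e+r(b+1).
\]
Let $E$ be a coherent sheaf of rank $r$ and degree $e$ on $\PP^1$ with $H^1(E(-2))=0$.
It is a direct sum of a torsion sheaf and of line bundles of positive degrees.
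In particular, $E$ is globally generated and $h^0(E(b))=n_b$ for $b\ge-2$.

\begin{definition}
A {\it based sheaf} is such a sheaf $E$ together with isomorphisms
$\beta_b\colon k^{n_b}\to H^0(E(b))$ for $b\in J$.
The $\beta_b$ present $E$ as a quotient of $\bigoplus_{b\in J}\cO(-b)^{\oplus n_b}$.
We denote by $Y=Y(r,e)$ the open subscheme of the Quot scheme of this bundle
which parametrizes based sheaves.
\end{definition}

\subsection{Pencils of matrices}

Every coherent sheaf $E$ with $H^1(E(-1))=0$ has a canonical resolution
\begin{equation}\label{eq:res}
0\longrightarrow H^0(E(-1))\otimes\cO(-1)\longrightarrow H^0(E)\otimes\cO\longrightarrow E\longrightarrow0,
\end{equation}
and this also holds in flat families.
Set $A=k^e$, $B=k^{e+r}$ and
\[
M=\Hom(A\otimes\cO(-1),B\otimes\cO)=\Hom(A,B\otimes S_1),\qquad G=\GL(A)\times\GL(B).
\]
We call an element $\varphi\in M$ a {\it pencil}, and we write $E_\varphi$ for its cokernel sheaf.
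Let $M^0\subset M$ be the open set where $\varphi$ is injective as a map of sheaves and $H^1(E_\varphi(-2))=0$.
By \eqref{eq:res}, $M^0$ parametrizes our sheaves $E$ equipped with bases of $H^0(E(-1))$ and $H^0(E)$.
Its $G$-orbits correspond to the isomorphism classes of these sheaves.

For $b\ge-2$, the spaces $H^0(E_\varphi(b))$ form a $G$-equivariant vector bundle $\mathcal V_b$ on $M^0$.
Let $\widehat Y\to M^0$ be the bundle of pairs of bases of $\mathcal V_{-2}$ and $\mathcal V_5$.
Forgetting the basis of $H^0(E(-1))$ makes $\widehat Y$ a principal $\GL(A)$-bundle over $Y$.

\begin{lem}\label{lem:pencil}
\begin{itemize}
\item[(i)] The complement of $M^0$ in $M$ has codimension at least two.
In particular, $Y$ is a smooth irreducible variety.
\item[(ii)] For $\varphi\in M$, let $C_\varphi$ be the complex $A\otimes\cO(-1)\to B\otimes\cO$ in degrees $-1$ and $0$.
The cokernel of the differential $\operatorname{Lie}G\to M$ of the orbit map at $\varphi$
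is $\Hom(C_\varphi,C_\varphi[1])$, taken in the derived category of $\PP^1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) If $\varphi$ is not injective, then neither of its two coefficient matrices is injective.
This has codimension at least two.
If $\varphi$ is injective, then $H^1(E_\varphi(-2))$ is the cokernel of
$A\otimes H^1(\cO(-3))\to B\otimes H^1(\cO(-2))$.
This is an $(e+r)\times2e$ matrix whose entries are the coordinates of $M$.
It fails to be surjective in codimension $e-r+1\ge2$.

(ii) There are no higher Ext groups among $\cO(-1)$ and $\cO$.
So the morphisms $C_\varphi\to C_\varphi[1]$ are the chain maps modulo homotopy.
The chain maps form the space $M$, and the homotopies form $\operatorname{Lie}G$.
\end{proof}

For a vector bundle $F$ on $\PP^1$ and $l\ge 0$, let $Y_{F,l}\subset Y$ be the locus where
$E\cong F\oplus\mathcal T$ for some torsion sheaf $\mathcal T$ of length $l$.
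Only finitely many of these loci are nonempty.

\begin{lem}\label{lem:strata}
Assume that $Y_{F,l}$ is not empty.
\begin{itemize}
\item[(i)] Its codimension is at least $\dim\Ext^1(F,F)+rl$.
For $l\le1$, it is irreducible and equality holds.
\item[(ii)] If $l=0$ and $\Ext^1(F,F)=0$, then $Y_{F,0}$ is open, and
$\prod_{b\in J}\Isom(k^{n_b},H^0(F(b)))\to Y_{F,0}$ is a principal $\Aut(F)$-bundle.
\end{itemize}
\end{lem}

\begin{proof}
We may compute codimensions in $M^0$.
The stabilizer of $\varphi\in M^0$ is $\Aut(E_\varphi)$.
It is smooth, being open in a vector space.
By Lemma \ref{lem:pencil} (ii), the orbit corresponding to $E=F\oplus\mathcal T$ has codimension
\[
\dim\Ext^1(E,E)=\dim\Ext^1(F,F)+rl+\dim\Ext^1(\mathcal T,\mathcal T).
\]
The sheaves $\mathcal T$ of length $l$ supported at exactly $m$ points
form finitely many families with $m$ parameters,
and they satisfy $\dim\Ext^1(\mathcal T,\mathcal T)\ge m$.
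For $l\le1$ there is a single irreducible family of pairwise non-isomorphic sheaves,
and equality holds. This proves (i).

In the situation of (ii), the orbit is open and equal to $G/\Aut(F)$.
So the universal sheaf is isomorphic to $F$ locally in the smooth topology of $Y_{F,0}$.
The associated principal bundle $\Isom(F,E)$ is the product in the statement.
\end{proof}

Let $\mathcal A$ be the ring of regular functions on the total space of
$\mathcal V_{-2}^\vee\oplus\mathcal V_5$ over $M^0$.
It is an algebra over $k[M]$.

\begin{prop}\label{prop:transfer}
Let $\Delta\in k[M]$ be an $e\times e$ minor of the linear map $\varphi\colon A\to B\otimes S_1$.
If $k[Y]$ is finitely generated, then so is $\mathcal A[1/\Delta]$.
\end{prop}

\begin{proof}
On $M^0$ we have an equivariant exact sequence
\[
0\longrightarrow\mathcal V_{-2}\longrightarrow A\otimes H^1(\cO(-3))\otimes\cO_{M^0}
\longrightarrow B\otimes H^1(\cO(-2))\otimes\cO_{M^0}\longrightarrow0 .
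\]
So $\det\mathcal V_{-2}\cong(\det A)^{\otimes2}\otimes\cO_{M^0}$ as $\GL(A)$-equivariant line bundles.
The exterior product of the basis of $\mathcal V_{-2}$ is therefore an invertible function $\theta$ on $\widehat Y$.
When we move a point of $\widehat Y$ by $g\in\GL(A)$, the value of $\theta$ is multiplied by $(\det g)^2$,
and the value of $\Delta$ by $(\det g)^{-1}$.
Hence $h=\Delta^2\theta$ belongs to $k[Y]$, and
\[
k[\widehat Y][1/\Delta]^{\GL(A)}=k[Y][1/h].
\]
Where $\Delta\neq0$, the inverse of the submatrix defining $\Delta$ is an equivariant map to $\GL(A)$.
By (F2), $k[\widehat Y][1/\Delta]$ is finitely generated.
Since $\widehat Y$ is the bundle of bases of $\mathcal V_{-2}$ and $\mathcal V_5$,
\[
\mathcal A[1/\Delta]=\Bigl(k[\widehat Y][1/\Delta]\otimes k\bigl[(k^{n_{-2}})^*\oplus k^{n_5}\bigr]\Bigr)^{\GL_{n_{-2}}\times\GL_{n_5}} .
\]
We conclude by (F1).
\end{proof}

\subsection{A slice at a singular pencil}

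From now on we assume that $e=58+r+7c$ with $c\ge0$.
We take $P$ and $Q$ as in Definition \ref{def:T}, and $N=S_5$. Set
\[
K_0=(Q\otimes\cO)\oplus\cO(1)^{\oplus(r+c+8)},\qquad
K_1=(P\otimes\cO(-5))\oplus\cO(-6)^{\oplus c}.
\]
Then $\operatorname{rank}K_0-\operatorname{rank}K_1=r$ and $\deg K_0-\deg K_1=e$.
Moreover $\Ext^1(K_i,K_i)=0$ for $i=0,1$.
We have exact sequences
\begin{equation}\label{eq:K}
\begin{aligned}
&0\longrightarrow A_0\otimes\cO(-1)\xrightarrow{\ \alpha_0\ }B_0\otimes\cO\longrightarrow K_0\longrightarrow0,\\
&0\longrightarrow K_1\longrightarrow A_1\otimes\cO(-1)\xrightarrow{\ \alpha_1\ }B_1\otimes\cO\longrightarrow0 .
\end{aligned}
\end{equation}
The first is \eqref{eq:res} for $K_0$.
The second is obtained from \eqref{eq:res} for $K_1^\vee(-1)$ by dualizing and twisting.
Comparing ranks and degrees, we may identify $A=A_0\oplus A_1$ and $B=B_0\oplus B_1$.
We consider the pencils
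\[
\varphi_\psi=\begin{pmatrix}\alpha_0&\psi\\0&\alpha_1\end{pmatrix},\qquad
\psi\in\Psi=\Hom(A_1\otimes\cO(-1),B_0\otimes\cO).
\]
Let $z(\psi)\in Z=\Hom(K_1,K_0)$ be the composite of $\psi$ with the inclusion and the projection in \eqref{eq:K}.
The linear map $z\colon\Psi\to Z$ is surjective, since $\Ext^1(K_1,\cO(-1))=0$ and $\Ext^1(\cO,\cO)=0$.
By the snake lemma,
\begin{equation}\label{eq:snake}
\ker\varphi_\psi=\ker z(\psi)\quad\text{and}\quad E_{\varphi_\psi}=\operatorname{coker}z(\psi),
\end{equation}
and the same holds for the families over $\Psi$.

The linear maps $\alpha_i\colon A_i\to B_i\otimes S_1$ are injective;
for $i=1$ this follows from $H^0(K_1(1))=0$.
We choose a nonzero maximal minor of each, and let $\Delta$ be the $e\times e$ minor
formed by the union of their rows.
As $\varphi_\psi$ is block triangular, $\Delta(\varphi_\psi)$ is a nonzero constant.

\begin{lem}\label{lem:smooth}
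The map $\mu\colon G\times\Psi\to M$, $(g,\psi)\mapsto g\cdot\varphi_\psi$, is smooth.
\end{lem}

\begin{proof}
For $\psi=0$ the complex $C_{\varphi_\psi}$ is isomorphic to $K_0\oplus K_1[1]$ in the derived category.
By Lemma \ref{lem:pencil} (ii), the cokernel of $\operatorname{Lie}G\to M$ at this point is
\[
\Ext^1(K_0,K_0)\oplus\Ext^1(K_1,K_1)\oplus\Ext^2(K_0,K_1)\oplus\Hom(K_1,K_0),
\]
according to the four blocks of $M$.
The first three terms vanish, and the last one is the image of the block $\Psi$.
So $\mu$ is smooth at $(1,0)$.

By equivariance, the smooth locus of $\mu$ is $G\times U$ for an open set $U\subset\Psi$.
Let $\lambda(s)\in G$ act by the scalar $s$ on $A_0$ and $B_0$, and trivially on $A_1$ and $B_1$.
Then $\mu(g,s\psi)=\mu(g\lambda(s),\psi)$, so $U$ is stable under scaling.
Since $0\in U$, we have $U=\Psi$.
\end{proof}

\begin{prop}\label{prop:slice}
If $\mathcal A[1/\Delta]$ is finitely generated, then so is $T$.
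\end{prop}

\begin{proof}
First we restrict to the slice.
Let $\Psi^0$ be the set of $\psi$ with $\varphi_\psi\in M^0$, so that $\mu^{-1}(M^0)=G\times\Psi^0$.
Since $\mu$ is flat, the complement of $\Psi^0$ has codimension at least two by Lemma \ref{lem:pencil} (i).
Let $\mathcal A_\Psi$ be the ring of regular functions on the total space of the pull-back of
$\mathcal V_{-2}^\vee\oplus\mathcal V_5$ to $\Psi^0$.
Flat base change and the equivariance of the bundles give
\[
\mathcal A\otimes_{k[M]}k[G\times\Psi]\cong k[G]\otimes\mathcal A_\Psi .
\]
So $(k[G]\otimes\mathcal A_\Psi)[1/\mu^*\Delta]$ is finitely generated.
Since $\Delta(\varphi_\psi)$ is a nonzero constant, evaluation at $1\in G$ maps this ring onto $\mathcal A_\Psi$.
Thus $\mathcal A_\Psi$ is finitely generated.

Second we compute $\mathcal A_\Psi$.
By \eqref{eq:snake}, we have an exact sequence $0\to K_1\to K_0\to E\to0$ over $\Psi^0$,
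whose first map is $z=z(\psi)$.
Note that $H^1(K_1(5))=0$ and $H^0(K_0(-2))=0$.
The cohomology sequences and Serre duality give
\[
\mathcal V_5=\frac{H^0(K_0(5))}{z\bigl(H^0(K_1(5))\bigr)},\qquad
\mathcal V_{-2}^\vee=\frac{\Hom(K_1,\cO)}{\Hom(K_0,\cO)\circ z},
\]
as quotients of trivial bundles on $\Psi^0$.
Here $H^0(K_1(5))=P$ and $\Hom(K_0,\cO)=Q^*$.
Regular functions on an affine space extend across subsets of codimension at least two.
So $\mathcal A_\Psi$ is the ring of polynomials in
$\psi$, $\tilde y\in\Hom(K_1,\cO)$ and $\tilde w\in H^0(K_0(5))$ which are invariant under
\begin{equation}\label{eq:transl}
\tilde y\longmapsto\tilde y+u\circ z,\qquad\tilde w\longmapsto\tilde w+z(p)\qquad(u\in Q^*,\ p\in P).
\end{equation}
Let $\mathcal A_Z$ be the ring of polynomials in $(z,\tilde y,\tilde w)$ invariant under \eqref{eq:transl},
where now $z\in Z$ is a free variable.
Splitting the linear surjection $\Psi\to Z$, we see that $\mathcal A_\Psi$ is a polynomial ring over $\mathcal A_Z$.
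Hence $\mathcal A_Z$ is finitely generated.

Third we remove the auxiliary summands of $K_0$ and $K_1$.
For $s\in\mathbb G_m$, let $\tau_0(s)\in\Aut(K_0)$ and $\tau_1(s)\in\Aut(K_1)$ be the multiplication by $s$
on the summands $\cO(1)$ and $\cO(-6)$, respectively, and the identity on the other summands.
The action
\[
(z,\tilde y,\tilde w)\longmapsto\bigl(\tau_0(s)\,z\,\tau_1(s),\ \tilde y\,\tau_1(s),\ \tau_0(s)\,\tilde w\bigr)
\]
commutes with \eqref{eq:transl}, since $u\,\tau_0(s)=u$ and $\tau_1(s)p=p$.
It defines a nonnegative grading of $\mathcal A_Z$.
The variables of degree zero are the components
\[
\gamma\in\Hom(P\otimes\cO(-5),Q\otimes\cO),\qquad y\in\Hom(P\otimes\cO(-5),\cO),\qquad w\in H^0(Q\otimes\cO(5))
\]
of $z$, $\tilde y$ and $\tilde w$.
These three spaces are $\Hom(P,Q\otimes N)$, $\Hom(P,N)$ and $Q\otimes N$,
and \eqref{eq:transl} acts on them as in Definition \ref{def:T}.
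So the degree zero part of $\mathcal A_Z$ is $T$, and we conclude by (F3).
\end{proof}

Combining Propositions \ref{prop:T}, \ref{prop:transfer} and \ref{prop:slice},
we arrive at the following statement, which holds over any field.

\begin{thm}\label{thm:main}
Let $r,c\ge0$ and $e=58+r+7c$.
Then the ring of regular functions on $Y(r,e)$ is not finitely generated.
\end{thm}

\section{Scrolls, Quot schemes and square-zero actions}\label{sec:apps}

In this section we apply Theorem \ref{thm:main} in ranks one, zero and two.

\subsection{Rational normal scrolls (Proof of Theorem \ref{thm:A})}\label{sec:A}

Let $Y=Y(1,59)$, so that $n_b=60+b=\dim S_{59+b}$. Set
\[
W=\bigoplus_{b\in J}\Hom(S_{59+b},k^{n_b})
=(S_{57}^*)^{\oplus58}\oplus(S_{59}^*)^{\oplus60}\oplus(S_{64}^*)^{\oplus65}.
\]
Let $X\subset\PP(W)$ be the corresponding scroll and $I$ its ideal.
For $\Phi\in k[W]$, let $\mult\Phi$ be the order of $\Phi$ at a general point of the affine cone $\widehat X$ over $X$.
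This defines a valuation, and $I^{(m)}=\{\Phi\mid\mult\Phi\ge m\}$.
The three blocks of a point of $W$ are square matrices.
Let $\delta\in k[W]$ be the product of their determinants.

We set $Y_0=Y_{\cO(59),0}$ and $Y_1=Y_{\cO(58),1}$.
By Lemma \ref{lem:strata}, $Y_0$ is open, $Y_1$ is irreducible of codimension one,
and the rest of $Y$ has codimension at least two. Hence
\begin{equation}\label{eq:Y01}
k[Y]=\{f\in k[Y_0]\mid\ord_{Y_1}f\ge0\}.
\end{equation}
Since $\Aut(\cO(59))=\mathbb G_m$, the map $(\beta_b)\mapsto(\beta_b^{-1})$
identifies $Y_0$ with $\PP(W)\setminus\{\delta=0\}$.

\begin{lem}\label{lem:val}
On the function field of $\PP(W)$, the valuation $\mult$ is a positive multiple of $\ord_{Y_1}$.
\end{lem}

\begin{proof}
Let $x$ be an affine coordinate on $\PP^1$, and let $(t,\varepsilon)$ be coordinates on $\mathbb A^2$.
On $\PP^1\times\mathbb A^2$, let $\mathcal E\subset\cO(59)$ be the subsheaf of sections
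vanishing on the curve $x-t=\varepsilon=0$.
It has the Koszul resolution
\[
0\longrightarrow\cO(58)\xrightarrow{\ (x-t,\,-\varepsilon)\ }\cO(59)\oplus\cO(58)\longrightarrow\mathcal E\longrightarrow0 .
\]
The first map is injective on every fiber over $\mathbb A^2$, so $\mathcal E$ is flat over $\mathbb A^2$.
Its fiber is $\cO(59)$ for $\varepsilon\neq0$, and $\cO_t\oplus\cO(58)$ for $\varepsilon=0$.
For $b\in J$, the direct image of $\mathcal E(b)$ on $\mathbb A^2$ commutes with base change, and it has the basis
\[
\varepsilon,\quad x-t,\quad(x-t)^2,\quad\ldots,\quad(x-t)^{59+b}.
\]
Let $\beta_b^{-1}$ be given in this basis by an invertible matrix $c_b=(c_{b,ji})$,
where the column index $i$ starts from $0$.
This defines a morphism
\[
\rho\colon\mathbb A^2\times\prod_{b\in J}\GL_{n_b}\longrightarrow Y .
\]
It maps $\{\varepsilon\neq0\}$ onto $Y_0$, and $\{\varepsilon=0\}$ onto a dense subset of $Y_1$.
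So $f\mapsto\ord_\varepsilon\rho^*f$ is a positive multiple of $\ord_{Y_1}$.

It remains to identify this valuation with $\mult$.
Let $\lambda_i\in S_{59+b}^*$ be the coefficient of $(x-t)^i$, so that $\lambda_0=\mathrm{ev}_t$.
For $\varepsilon\neq0$, the $j$th row of $\beta_b^{-1}$ is
$\varepsilon^{-1}c_{b,j0}\lambda_0+\sum_{i\ge1}c_{b,ji}\lambda_i$.
Thus $\rho$ is given in $\PP(W)$ by the vector $\xi+\varepsilon\eta$, where
\[
\xi=\bigl(c_{b,j0}\,\mathrm{ev}_t\bigr)_{b,j},\qquad\eta=\Bigl(\sum_{i\ge1}c_{b,ji}\lambda_i\Bigr)_{b,j}.
\]
For general $(t,c)$, the point $\xi$ is a general point of $\widehat X$.
It lies in the linear space $W_t\subset\widehat X$ over $t$,
and $\eta$ is a general vector in a complement of $W_t$.
This complement surjects onto the normal space $W/T_\xi\widehat X$, because $W_t\subset T_\xi\widehat X$.

Let $\Phi$ be a form with $\mult\Phi=m$.
Near $\xi$ it belongs to $I^m$, so its initial form $\Phi_m$ at $\xi$
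is a nonzero form of degree $m$ on this normal space.
Hence $\Phi(\xi+\varepsilon\eta)=\varepsilon^m\Phi_m(\eta)+\cdots$ has order exactly $m$ in $\varepsilon$.
Taking quotients of forms of the same degree, we obtain the lemma.
\end{proof}

Set $d=\deg\delta$ and $m=\mult\delta$. By \eqref{eq:Y01} and Lemma \ref{lem:val},
\[
k[Y]=\bigl\{\Phi/\delta^j\ \big|\ j\ge0,\ \Phi\in I^{(jm)}\text{ homogeneous of degree }jd\bigr\}.
\]
So $k[Y]$ is a quotient of $\bigoplus_{j\ge0}(I^{(jm)})_{jd}$.
This is the part of the bigraded algebra $\mathcal R_s(I)$ whose degrees are multiples of $(d,m)$.
By Gordan's lemma, it is finitely generated if $\mathcal R_s(I)$ is.
Theorem \ref{thm:main} now shows that $\mathcal R_s(I)$ is not finitely generated.

Finally, let $X'\subset\PP(W\oplus W')$ be a scroll obtained from $X$ by adding further values $a_i$,
and let $I'$ be its ideal.
The projection to $W$ maps the cone over $X'$ onto $\widehat X$.
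So a polynomial on $W$ has the same order along $X'$ as along $X$.
Thus $\mathcal R_s(I)$ is the part of $\mathcal R_s(I')$ of degree zero in the coordinates of $W'$.
By (F3), $\mathcal R_s(I')$ is not finitely generated either.
This completes the proof of Theorem \ref{thm:A}. \qed

\subsection{Quot schemes of points (Proof of Theorem \ref{thm:B})}\label{sec:B}

Here $k$ is arbitrary.
For $(r,e)=(0,58)$, we have $n_b=58$ for all $b$.
By definition, $Y=Y(0,58)$ is an open subset of the smooth projective variety $\Quot_{58}(\mathcal N)$.
Let $s$ be a homogeneous element of its Cox ring $R$
whose divisor is the divisorial part of the complement of $Y$.
Then $k[Y]$ is the degree zero part of $R[1/s]$.
If $R$ were finitely generated, $k[Y]$ would be finitely generated too.
This contradicts Theorem \ref{thm:main}. \qed

\subsection{Square-zero actions (Proof of Theorem \ref{thm:C})}\label{sec:C}

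Let $Y=Y(2,67)$ and $F=\cO(33)\oplus\cO(34)$.
Any other vector bundle $F'$ of rank two and degree $67$ is $\cO(i)\oplus\cO(j)$ with $j-i\ge3$,
so that $\dim\Ext^1(F',F')\ge2$.
By Lemma \ref{lem:strata} (i), the corresponding loci have codimension at least two,
and so do the loci where $E$ has torsion.
Hence $k[Y]=k[Y_{F,0}]$.

We have $\Aut(F)=S_1\rtimes\mathbb G_m^2$. The representation of $S_1\cong\mathbb G_a^2$ in Theorem \ref{thm:C} is
\[
V=\bigoplus_{b\in J}\Hom\bigl(k^{n_b},H^0(F(b))\bigr).
\]
Let $\delta\in k[V]$ be the product of the determinants of the three blocks.
It is invariant under $S_1$ and semi-invariant under $\mathbb G_m^2$.
By Lemma \ref{lem:strata} (ii),
\[
k[Y]=k[V][1/\delta]^{\Aut(F)}=\bigl(k[V]^{\mathbb G_a^2}[1/\delta]\bigr)^{\mathbb G_m^2}.
\]
If $k[V]^{\mathbb G_a^2}$ were finitely generated, then $k[Y]$ would be finitely generated by (F1).
This contradicts Theorem \ref{thm:main} with $r=2$ and $c=1$. \qed

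\end{document}
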